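\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cc}{\mathrm c}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\mathrel{\triangleleft}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
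\DeclareMathOperator{\Pf}{Pf}

\title{\bf Bulk statistics of Wigner-type matrices without fullness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the bulk gap statistics of Hermitian random matrices with independent centered entries and a primitive variance profile. We impose no lower bound on individual variances and no condition on the covariance of the real and imaginary parts. Let $\Gamma_+$ be the mean squared Hilbert--Schmidt distance from the real matrices, minimized over diagonal unitary conjugations. The statistics are those of the GOE if and only if $\Gamma_+\to0$, and those of the GUE if and only if $\Gamma_+\to\infty$. In general they are given, up to an error $N^{-c}$, by an explicit Pfaffian process with one parameter for each row. The only exceptions are the eigenvalues very close to zero of an almost purely imaginary matrix. We show that these follow an explicit Gaussian model.
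\end{abstract}

{\small\noindent{\bf Keywords:} Local spectral statistics, Time reversal symmetry, Pfaffian process\\
{\bf AMS Subject Classification:} 60B20, 15B52}

\tableofcontents

\section{Introduction}

Wigner predicted that the gaps between the eigenvalues of a large random matrix depend only on its symmetry type. For Wigner matrices this is now a theorem; see \cite{EY} for the history. Ajanki, Erd\H os and Kr\"uger \cite{AEK} extended it to \emph{Wigner-type} matrices, whose variances $s_{ij}=\E|h_{ij}|^2$ need not have constant row sums.

Their universality theorem \cite[Theorem 1.16]{AEK} assumes that the matrix is \emph{$q$-full}: either it is real and all $s_{ij}\ge q/N$, or the covariance matrices of $(\Re h_{ij},\Im h_{ij})$ are bounded below by $q/N$. This hypothesis leaves room for a Gaussian component, and it decides the symmetry class in advance. The local law of \cite{AEK} needs neither. We ask what the bulk statistics are under the hypotheses of the local law alone.

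The extension of bulk universality to correlated entries \cite{EKS} retains fullness. Vanishing variances have been allowed for band matrices \cite{BEYY2,XYYY,YY,ER2}, with a stochastic variance matrix and within a fixed symmetry class. Between the classes, Pandey and Mehta \cite{PM} solved the model $\mathrm{GOE}+aN^{-1/2}\mathrm{GUE}$. The work closest to ours is by Eisley and Zhang \cite{EZ}. They proved that its gap statistics persist when the first summand is a real generalized Wigner matrix and the second is an independent Wigner matrix with the covariances of the GUE.

Here we remove fullness altogether. The covariance structure of each entry is arbitrary, and every bulk energy is covered, with an error of the same form as in \cite{AEK} (Theorems \ref{thm:main} and \ref{thm:origin}). In particular we obtain necessary and sufficient conditions for GOE, GUE and Pandey--Mehta statistics (Corollary \ref{cor:class}). These three do not exhaust the possibilities, since a single complex row already changes the limit.

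The proof has four steps. First we bound overlaps of eigenvectors with one another and with their complex conjugates. Bounds of the first kind are due to Cipolloni, Erd\H os and Schr\"oder \cite{CES} for Wigner matrices and to Erd\H os and Riabov \cite{ER1} for Wigner-type matrices. We need the second kind with its precise dependence on the distance from the real matrices, and we prove both by a self-improving inequality in the spirit of \cite{CES}. Second, we move all symmetry breaking into a few rows and give the remaining block a Gaussian component. The use of eigenvector equidistribution to add such a component comes from \cite{XYYY}. Third, we apply the homogenization theorem of Landon, Sosoe and Yau \cite{LSY} to that block and reduce the problem to a small matrix pencil. Finally, we realize the same pencil in a solvable circular model, which is related to \cite{PS,MOW,KLZF}.

\subsection{Set-up and main results}

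Let $H=H^*$ be an $N\times N$ matrix whose entries $h_{ij}$, $i\le j$, are independent and centered. Its eigenvalues are $\lambda_1\le\dots\le\lambda_N$. Put $S=(s_{ij})$ and $T=(t_{ij})$, where $t_{ij}=\E h_{ij}^2$. The quadratic vector equation (QVE)
\[
-1/m_i(z)=z+(Sm(z))_i,\qquad \Im z>0,
\]
has a unique solution with $\Im m_i>0$. Its average is the Stieltjes transform of the density of states $\rho$. We fix an energy $\tau$, which may depend on $N$, and assume the following with constants independent of $N$, the \emph{model parameters}.
\begin{itemize}
\item[(A)] $s_{ij}\le C_0/N$.
\item[(B)] $(S^L)_{ij}\ge p_0/N$.
\item[(C)] $\rho(\tau)\ge\rho_*>0$, and $m:=m(\tau+\ii0)$ satisfies $|m_i|\le P$.
\item[(D)] $\E|h_{ij}|^k\le C_ks_{ij}^{k/2}$ for all $k\ge1$.
\end{itemize}
These are the assumptions of \cite{AEK} at a bulk energy, except that $m$ is required to be bounded only at $\tau$. That bound is automatic in the bulk if $L=1$ or if $\tau$ stays away from zero; see the discussion of \cite[Corollary 1.8]{AEK}. We write $v:=\Im m$ and $i(\tau):=\lceil N\int_{-\infty}^\tau\rho\rceil$. A \emph{gauge transformation} is a conjugation of $H$ by a deterministic diagonal unitary matrix. It changes neither $S$ nor the spectrum.

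\begin{definition}[Symmetry breaking parameters]\label{def:par}
For a sign $\sigma$ put $y_{ij}:=\Im h_{ij}$ if $\sigma=+$, and $y_{ij}:=-\Re h_{ij}$ if $\sigma=-$. Let
\[
\Gamma_\sigma:=\min_{\text{gauges}}\ \sum_{i,j}v_iv_j\,\E y_{ij}^2 .
\]
Pass to any minimizing gauge, order the indices so that $b_i:=\sum_jv_j\E y_{ij}^2$ is non-increasing, and set
\[
\beta_i^\sigma:=\frac1{(Sv)_i}\Big(\frac12v_i\E y_{ii}^2+\sum_{j>i}v_j\E y_{ij}^2\Big).
\]
Finally, define
\begin{equation}\label{psiH}
\nu_i:=4\beta_i^+(1-\beta_i^+)\frac{v_i^2}{|m_i|^2},\qquad
\psi_H(k):=\prod_{i=1}^N(1-\nu_i+\nu_ik^2).
\end{equation}
\end{definition}

The weights $v_i$ are of order one (Lemma \ref{lem:stab}). Multiplying a row by $\ii$ exchanges the real and imaginary parts of its off-diagonal entries, so minimality gives $\beta_i^\sigma\le1/2$. Since $Sv=v/|m|^2$, it follows that
\begin{equation}\label{sumnu}
0\le\nu_i\le1,\qquad \Gamma_+\le\sum_i\nu_i\le2\Gamma_+ .
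\end{equation}

\begin{definition}[Limit processes]
Let $\mathfrak P$ be the set of functions
\[
\psi(k)=e^{\gamma(k^2-1)}\prod_{j\ge1}(1-\nu_j+\nu_jk^2),\qquad\gamma\ge0,\quad\nu_j\in[0,1],\quad\sum_j\nu_j<\infty .
\]
For $\psi\in\mathfrak P$ put
\begin{equation}\label{kernel}
\mathsf s(r)=\int_0^1\cos(\pi kr)\,\dd k,\quad
D(r)=\int_0^1k\psi(k)\sin(\pi kr)\,\dd k,\quad
J(r)=\int_1^\infty\frac{\sin(\pi kr)}{k\psi(k)}\,\dd k .
\end{equation}
Let $\mathcal P_\psi$ be the stationary point process with correlation functions
\[
\rho_n(x_1,\dots,x_n)=\Pf\big[\mathbf K(x_a-x_b)\big]_{a,b=1}^n,\qquad
\mathbf K=\begin{pmatrix}D&\mathsf s\\-\mathsf s&-J\end{pmatrix}.
\]
Define $\mathcal P_\infty$ in the same way with $D=J=0$. We write $\E_\psi F$ for the expectation of $F(x_1,\dots,x_n)$, where $0<x_1<x_2<\dots$ are the positive points under the Palm measure of $\mathcal P_\psi$.
\end{definition}

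The existence of $\mathcal P_\psi$ is shown in Section \ref{sec:circ}. The processes $\mathcal P_1$ and $\mathcal P_\infty$ are the bulk limits of the GOE and the GUE, and $\psi=e^{\gamma(k^2-1)}$ gives the Pandey--Mehta process. For a smooth, compactly supported $F:\mathbb R^n\to\mathbb R$ we abbreviate
\[
\mathcal G_F(H):=\E F\Big(\big(N\rho(\tau)(\lambda_{i(\tau)+j}-\lambda_{i(\tau)})\big)_{j=1}^n\Big).
\]

\begin{theorem}[Gap statistics]\label{thm:main}
Assume \emph{(A)--(D)} and, for some $\delta>0$,
\begin{equation}\label{generic}
\Gamma_-+N|\tau|\ge N^\delta .
\end{equation}
Then there are $c,C>0$, depending only on $\delta$, $F$ and the model parameters, such that
\[
\big|\mathcal G_F(H)-\E_{\psi_H}F\big|\le CN^{-c}.
\]
\end{theorem}

\begin{corollary}[Classification]\label{cor:class}
Consider a sequence of matrices satisfying \emph{(A)--(D)} and \eqref{generic}. The gap statistics $\mathcal G_F(H)$ converge, for all $n$ and $F$, to those of
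\begin{itemize}
\item[(i)] the GOE if and only if $\Gamma_+\to0$;
\item[(ii)] the GUE if and only if $\Gamma_+\to\infty$;
\item[(iii)] the Pandey--Mehta process with parameter $\gamma$ if and only if $2\Gamma_+\to\gamma$ and $\max_i\nu_i\to0$;
\item[(iv)] $\mathcal P_\psi$, $\psi\in\mathfrak P$, if and only if $\psi_H\to\psi$ locally uniformly.
\end{itemize}
The possible subsequential limits are exactly the $\mathcal P_\psi$ with $\psi\in\mathfrak P\cup\{\infty\}$, and they are pairwise distinct.
\end{corollary}

Condition \eqref{generic} fails only for $O(N^\delta)$ eigenvalues of an almost purely imaginary matrix. The next theorem treats those. Given $\beta\in[0,1/2]^N$, let $H^\beta$ be the Gaussian Wigner-type matrix with zero diagonal whose off-diagonal entries have independent real and imaginary parts, of variances $(\beta_i+\beta_j)/N$ and $(1-\beta_i-\beta_j)/N$ respectively.

\begin{theorem}[Gap statistics at the origin]\label{thm:origin}
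There is an absolute constant $\delta_0>0$ with the following property. Assume \emph{(A)--(D)} and $\Gamma_-+N|\tau|\le N^{\delta_0}$. Let $\lambda_k^\beta$ be the eigenvalues of $H^\beta$ with $\beta=\beta^-$, and let $i=i(\tau)$ be the index defined by $H$. Then
\[
\Big|\mathcal G_F(H)-\E F\Big(\big(\tfrac N\pi(\lambda^\beta_{i+j}-\lambda^\beta_i)\big)_{j=1}^n\Big)\Big|\le CN^{-c}.
\]
\end{theorem}

Taking $\delta=\delta_0$, the two theorems cover every matrix and every energy satisfying (A)--(D). In the window of Theorem \ref{thm:origin} we identify the law with a Gaussian model, but we do not compute it in closed form or classify its limits.

\begin{remark}[Examples]
A $q$-full real matrix has $\Gamma_+=0$ and $\Gamma_-\ge cN$, and a $q$-full complex matrix has $\Gamma_\pm\ge cN$. Thus Theorem \ref{thm:main} and \eqref{toGUE} below contain \cite[Theorem 1.16]{AEK}.

Replace the first row of a real Wigner matrix by complex entries of the same variance with $\E h_{1j}^2=0$. The limit is then $\psi(k)=\tau^2/4+(1-\tau^2/4)k^2$. It depends on the energy and is not of Pandey--Mehta type.

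Condition \eqref{generic} cannot be omitted from Theorem \ref{thm:main}. For $\beta=0$ and odd $N$, the matrix $H^\beta$ has $\Gamma_+\ge cN$ and $\lambda_{i(0)}=0$. The following eigenvalues have limiting density $1-\mathsf s(2r)$ \cite{Me}, whereas the GUE gives $1-\mathsf s(r)^2$.
\end{remark}

\begin{convention}[Notation]
The relations $\lesssim$ and $\sim$ hide constants depending on the model parameters. An event holds with overwhelming probability (w.o.p.) if it fails with probability $O(N^{-C})$ for every $C$. We write $X\prec Y$ if $|X|\le N^\eps Y$ w.o.p.\ for every $\eps>0$, uniformly in all deterministic parameters. Two random vectors are \emph{close} if, for some $c>0$, they can be coupled so that their $\ell^\infty$-distance exceeds $N^{-c}$ with probability at most $N^{-c}$. Operations on vectors are entrywise, and vectors act as diagonal matrices. We put $a\cdot b=\sum_ja_jb_j$ and $V=\sum_jv_j=\pi N\rho(\tau)$. The norms $\|\cdot\|_2$ and $\|\cdot\|_\HS$ are not normalized. A bar denotes entrywise conjugation.
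\end{convention}

\section{Stability of the QVE}

\begin{lemma}[Stability]\label{lem:stab}
Assume \emph{(A)--(C)}.
\begin{itemize}
\item[(i)] We have $|m_i|\sim v_i\sim1$. The matrix $F_S=|m|S|m|$ has the simple eigenvalue $1$, and its other eigenvalues have modulus at most $1-c$. The matrix $S-m^{-2}$ has a bounded inverse on $\ell^2$ and $\ell^\infty$, and $m(z)$ extends to a bounded analytic function on a disc of radius $\sim1$ around $\tau$. Moreover
\begin{equation}\label{Rem}
\|\Re m\|_\infty\lesssim|\tau|,\qquad\sum_jv_j\Re m_j/|m_j|^2=-\tau V/2 .
\end{equation}
\item[(ii)] Let $c_*\sim1$ be small enough. If $\Gamma_-+N|\tau|>c_*N$, then $\|(T-m^{-2})^{-1}\|\lesssim1$. Otherwise $\|(T-|m|^{-2})^{-1}\|\lesssim1$ and $\Gamma_+\gtrsim N$.
\item[(iii)] Let $S'$ satisfy \emph{(A)}, and let $s'_{ij}\ge s_{ij}/2$ for all $i\ne j$ outside a set of at most $\sqrt N$ indices. If $\|(S'-S)m\|_\infty$ is small enough, then $S'$ satisfies \emph{(B)} and \emph{(C)}, and $\|m'-m\|_r\lesssim\|(S'-S)m\|_r$ for $r=2,\infty$. Likewise, deleting $\ell\le\sqrt N$ indices preserves \emph{(A)--(C)} and changes $m$ by $O(\ell/N)$.
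\end{itemize}
\end{lemma}

\begin{proof}
The QVE gives $|m_i|\gtrsim1$ and $Sv=v/|m|^2$. Hence $v\gtrsim S^Lv\gtrsim1$. The unit vector $f$ proportional to $v/|m|$ satisfies $F_Sf=f$. By (B), the matrix $F_S^L-cff^t$ has non-negative entries. It has the positive eigenvector $f$, so its norm is $1-c$. This proves the spectral gap.

Let $F_\circ$ be $F_S$ or the Hermitian matrix $F_T=|m|T|m|$. Since $|F_\circ x|\le F_S|x|$, unit vectors satisfy
\begin{equation}\label{modf}
\|F_\circ x\|_2\ge1-\eps\quad\Longrightarrow\quad\||x|-f\|_2\lesssim\eps^{1/2}.
\end{equation}
It follows that $F_\circ$ has at most one eigenvalue of modulus above $1-c$. Indeed, given two such orthonormal eigenvectors $x,x'$, apply \eqref{modf} to $x$, $x'$ and $(x+\ii^kx')/\sqrt2$. By polarization $x\bar x'$ is small in $\ell^1$, while $|x||x'|$ is near $f^2$, a contradiction.

Suppose that $\|(F_\circ-|m|^2m^{-2})x\|_2\le\eps$ for a unit vector $x$ and a small $\eps$. Then $\|F_\circ x-sx\|_2\lesssim\eps^{1/2}$ for a sign $s$, and so $\|(s-|m|^2m^{-2})f\|_2\lesssim\eps^{1/2}$. For $s=1$, the only possibility for $F_S$, this contradicts $v\gtrsim1$. For $s=-1$ it gives $\|\Re m\|_2\lesssim(\eps N)^{1/2}$, and hence $|\tau|\lesssim\eps^{1/2}$ by the QVE. A gauge transformation replaces $t_{ij}$ by $\bar e_it_{ij}e_j$ with $|e_j|=1$, so
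\[
2\Gamma_\pm=\big\|v/|m|\big\|_2^2\ \min_e\,\langle fe,(1\mp F_T)fe\rangle .
\]
Taking for $e$ the phases of $x$ yields $\Gamma_-\lesssim\eps N$. This proves the first claim of (ii). If instead $\Gamma_-\le c_*N$, then $F_T$ has an eigenvalue near $-1$ and therefore none near $1$. This proves the second claim.

Bounds on inverses pass from $\ell^2$ to $\ell^\infty$ because $\|S\|_{2\to\infty}\lesssim N^{-1/2}$. Analyticity follows from the implicit function theorem and uniqueness. The real part of the QVE reads $(|m|^{-2}+S)\Re m=-\tau\one$. Inverting it, and pairing it with $v$, gives \eqref{Rem}.

In (iii) the row sums of $S'$ are $\gtrsim1$, because $S'v$ is near $Sv$. For $i\ne j$, paths that pass through an exceptional index or use a diagonal entry contribute $o(1/N)$ to $(S^L)_{ij}$. Hence $S'$ satisfies (B) with $L+2$. The vector $f$ is fixed by $|m|S'|m|$ up to a small relative error, so the argument above bounds $(S'-m^{-2})^{-1}$. The implicit function theorem and uniqueness finish the proof. Minors are treated in the same way.
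\end{proof}

By Lemma \ref{lem:stab}, the local law \cite[Corollary 1.8 and the paragraph after it]{AEK} applies on an interval $I$ of length $\sim1$ centered at $\tau$. It states that $G(z)=(H-z)^{-1}$ satisfies
\begin{equation}\label{LL}
G_{ij}(z)-\delta_{ij}m_i(z)\prec(N\eta)^{-1/2},\qquad\sum_ja_j\big(G_{jj}(z)-m_j(z)\big)\prec\|a\|_\infty/\eta
\end{equation}
for $\Re z\in I$, $\eta=\Im z\ge N^{\eps-1}$ and deterministic $a$. Let $u_k$ be the eigenvectors, and let $\rho_a$ be the measure with Stieltjes transform $a\cdot m(z)$. Integrating \eqref{LL} along vertical half-lines gives, in the standard way,
\begin{equation}\label{count}
\sum_{\lambda_k\le x}\langle u_k,au_k\rangle-\rho_a(-\infty,x]\prec1/N,\qquad x\in I,\quad0\le a_j\lesssim1/N .
\end{equation}
The case $a=\one/N$ is eigenvalue rigidity. In particular $\lambda_{i(\tau)}-\tau\prec1/N$.

We will vary $S$ along paths. The function $\sum_j(\log m_j+zm_j)+\frac12m\cdot Sm$ is stationary in $m$ at the solution of the QVE, and its $z$-derivative is $\sum_jm_j$. Comparing at $z=\ii\infty$ shows that its imaginary part at $\tau$ is $\pi N\int_{-\infty}^\tau\rho$. Therefore
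\begin{equation}\label{index}
\frac{\dd}{\dd\theta}\,N\int_{-\infty}^\tau\rho_\theta=\frac1\pi\Re m_\theta\cdot\dot S_\theta v_\theta .
\end{equation}

We also use the cumulant expansion, see \cite[Proposition 3.2]{EKS}. It expresses $\E[wf(h)]$ as the sum over $k$ of the joint cumulants of $w$ with $k$ factors $h$ or $\bar h$, times the corresponding expected $k$-th derivatives of $f$, divided by $k!$. For a matrix entry $h$ these cumulants are $O(\|w\|_{L^2}N^{-k/2})$. Below, $f$ is built from resolvent entries that are polynomially bounded and are at most $N^{1/10}$ w.o.p. By the resolvent identity this persists when one matrix entry changes by $O_\prec(N^{-1/2})$. Thus the remainder is smaller than any given power of $N$ once the expansion is long enough, and we omit it.

\section{Bounds on eigenvector overlaps}

Fix a small $\omega>0$ and put
\[
K=N^\omega,\qquad\eta_0=K/N,\qquad W=\big((H-\tau)^2+\eta_0^2\big)^{-1/2}.
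\]
For $\eta_0\le\eta_1\le1$, summing over dyadic $\eta\in[\eta_0,\eta_1]$, we have
\begin{equation}\label{dyadic}
W\lesssim\eta_1^{-1}+\sum_\eta\Im G(\tau+\ii\eta).
\end{equation}
Hence $W_{jj}\prec1$. We define the \emph{direct} and the \emph{crossed} overlap of a vector $a$ by
\[
Q_\dd(a)=\|W^{1/2}aW^{1/2}\|_\HS,\qquad Q_\cc(a)=\|\overline W^{1/2}aW^{1/2}\|_\HS .
\]
If $\Gamma_-+N|\tau|\le c_*N$, put $\sigma=-$ and $\mu=1+\Gamma_-+N|\tau|$. Otherwise put $\sigma=+$ and $\mu=1+\Gamma_+$. Note that $\mu\lesssim N$. Finally let $|a|_\dd:=\|a\|_2+|a\cdot v|$.

\begin{proposition}[Overlaps]\label{prop:eth}
Assume \emph{(A)--(D)}. In any gauge, and uniformly in deterministic $a$,
\begin{gather}
Q_\dd(a)+\Big|\sum_ja_j\big(G_{jj}(\tau+\ii\eta_0)-m_j\big)\Big|\prec K|a|_\dd,\label{ethd}\\
Q_\cc(a)\prec K\min\Big\{(N/\mu)^{1/2}\|a\|_2,\ \big(1+\E\|\bar H-\sigma H\|_\HS^2\big)^{1/2}|a|_\dd\Big\}.\label{ethc}
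\end{gather}
\end{proposition}

Until the last step of the proof we work in a gauge minimizing $\Gamma_\sigma$. To treat both types $\#\in\{\dd,\cc\}$ together, put
\[
(H_\dd,T_\dd,W_\dd,\sigma_\dd,\mu_\dd)=(H,S,W,+,1),\qquad(H_\cc,T_\cc,W_\cc,\sigma_\cc,\mu_\cc)=(\bar H,T,\overline W,\sigma,\mu),
\]
and $|a|_\#=\|a\|_2+\mu_\#^{-1/2}|a\cdot v|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{nearS}
\E\|H_\#-\sigma_\#H\|_\HS^2+\|(T_\#-\sigma_\#S)v\|_2^2+|v\cdot(T_\#-\sigma_\#S)v|\lesssim\mu_\# .
\end{equation}

\subsection{The two-body stability operator}

\begin{lemma}[Solving the linear equation]\label{lem:solve}
Let $m_1,m_2\in\{m,\bar m\}$, $\eta\in[1/N,1]$ and $|b|_\#\le1$. There are vectors $p,p'$ and a number $\lambda$ such that, with $q=pm_2+p'm_1$,
\[
b=\big(T_\#-(m_1m_2)^{-1}\big)q+\lambda\one/N,\qquad|\lambda|\lesssim(N\eta)^{1/2}.
\]
Each of $p$, $p'$ and $q/v$ is the sum of a constant vector with entries $O((\mu_\#+N\eta)^{-1/2})$ and a vector of $\ell^2$-norm $O(1)$. The matrix $w=pH_\#+Hp'$ satisfies
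\begin{equation}\label{adm}
\E\|w\|_\HS^2\lesssim1,\qquad\Big|\sum_{j,l}v_jv_l\E w_{jl}\bar h_{jl}\Big|\lesssim\mu_\#^{1/2},\qquad\Big|\sum_{j,l}v_jv_l\E w_{jl}h_{jl}\Big|\lesssim\mu^{1/2}.
\end{equation}
If $\#=\dd$ and $m_1=m_2$, then $p'=0$ and $\lambda=0$.
\end{lemma}

\begin{proof}
The last bound in \eqref{adm} follows from the first two and $\E\|\bar H-\sigma H\|_\HS^2\lesssim\mu$. Write $\varsigma=\sigma_\#$.

\textsc{Stable case:} $\varsigma=+$ and $m_2=m_1$, or $\varsigma=-$ and $m_2=\bar m_1$. By Lemma \ref{lem:stab} we can solve the equation with $p'=0$, $\lambda=0$ and $\|p\|_2\lesssim1$. Put $\Sigma=\sum_jp_jv_j^2/|m_j|^2$. By \eqref{nearS}, the middle sum in \eqref{adm} is $\varsigma\Sigma+O(\mu_\#^{1/2})$. Also
\[
v\cdot b=(vq)\cdot\big(\varsigma|m|^{-2}-(m_1m_2)^{-1}\big)+O(\mu_\#^{1/2})=\pm2\ii\Sigma+O(\mu_\#^{1/2}).
\]
For $\varsigma=-$ we used $m=\ii v+O(|\tau|)$ and $|\tau|\sqrt N\le\mu^{1/2}$. Since $|v\cdot b|\le\mu_\#^{1/2}$, we obtain \eqref{adm}.

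\textsc{Critical case:} all other choices. For a vector $\phi$ put $[\phi]=v\cdot\phi/V$, $\phi^\circ=\phi-[\phi]\one$, and
\[
\cE_\#(\phi):=\big\langle v\phi,(|m|^{-2}-\sigma_\#T_\#)v\phi\big\rangle=\frac12\sum_{j,l}v_jv_l\,\E\big|\phi_j(H_\#)_{jl}-\sigma_\#h_{jl}\phi_l\big|^2 .
\]
The gap of $F_S$ gives $\cE_\dd(\phi)\gtrsim\|\phi^\circ\|_2^2$. We claim that
\begin{equation}\label{coerc}
\cE_\cc(\phi)\gtrsim\|\phi^\circ\|_2^2+\Gamma_\sigma|[\phi]|^2 .
\end{equation}
Since $\cE_\cc(\phi)\ge\cE_\dd(|\phi|)$, we can write $\phi=re+\chi$ with $r\ge0$, $|e_j|=1$ and $\|\chi\|_2^2\lesssim\cE_\cc(\phi)$. The gauge is minimizing, so $2r^2\Gamma_\sigma\le\cE_\cc(re)\lesssim\cE_\cc(\phi)$. Therefore
\[
\|\phi^\circ\|_2^2\lesssim\cE_\dd(\phi)\lesssim\cE_\cc(\phi)+\sum_{j,l}|\phi_j|^2\E|\bar h_{jl}-\sigma h_{jl}|^2\lesssim\cE_\cc(\phi)+r^2\Gamma_\sigma+\|\chi\|_2^2\lesssim\cE_\cc(\phi).
\]
Finally $2\Gamma_\sigma|[\phi]|^2=\cE_\cc(\phi-\phi^\circ)\lesssim\cE_\cc(\phi)$, which proves \eqref{coerc}.

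We look for a solution with $q=v\phi$ and $\lambda/N=-\varsigma N\eta[\phi]/V$. Pairing the equation with $v\phi$ gives
\[
-\varsigma\langle v\phi,b\rangle=\cE_\#(\phi)+N\eta|[\phi]|^2-\sum_j\epsilon_j|\phi_j|^2,\qquad\epsilon:=v^2\big(|m|^{-2}-\varsigma(m_1m_2)^{-1}\big).
\]
If $\varsigma=+$, then $\epsilon=0$. If $\varsigma=-$, then \eqref{Rem} gives $\epsilon_j=O(|\tau|)$ and $\sum_j\epsilon_j=\pm\ii\tau V+O(N\tau^2)$, so
\[
\sum_j\epsilon_j|\phi_j|^2=\pm\ii\tau V|[\phi]|^2+O\Big(|\tau|^{1/2}\big(\|\phi^\circ\|_2^2+N|\tau||[\phi]|^2\big)\Big).
\]
Since $|\tau|\le c_*$ in this case, the quadratic form has in both cases modulus $\gtrsim\|\phi^\circ\|_2^2+(\mu_\#+N\eta)|[\phi]|^2$. Thus the equation is uniquely solvable. As $|\langle v\phi,b\rangle|\lesssim\|\phi^\circ\|_2+\mu_\#^{1/2}|[\phi]|$, the solution satisfies $\|\phi^\circ\|_2\lesssim1$ and $|[\phi]|\lesssim(\mu_\#+N\eta)^{-1/2}$.

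Set $p=v\phi/(m_2-\varsigma m_1)$ and $p'=-\varsigma p$. The factor $v/(m_2-\varsigma m_1)$ equals $\pm\ii/2$, up to $O(|\tau|)$ if $\varsigma=-$. Hence $p$ has the stated form. Its constant part multiplies $H_\#-\varsigma H$ in $w$, and the middle sum in \eqref{adm} equals $(vp)\cdot(\bar T_\#-\varsigma S)v$. So \eqref{adm} follows from \eqref{nearS}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:eth}}

Consider spectral parameters $z=\tau\pm\ii\eta$ with $\eta\in[\eta_0,1/K]$. Let $g(z)$ be the diagonal of $G(z)$ minus $m$ or $\bar m$, according to the half-plane. By \eqref{LL}, $g_j\prec K^{-1/2}$. Suppose that for some deterministic $\Lambda\in[K,N]$ and all deterministic $a$,
\begin{equation}\label{ind}
Q_\#(a)\prec\Lambda|a|_\#,\qquad\text{and}\qquad a\cdot g(z)\prec\Lambda(N\eta)^{1/2}\|a\|_2\quad\text{if }a\cdot v=0 .
\end{equation}
This is trivial for $\Lambda=N$. We will show that $\Lambda$ can be replaced by $K^{-1/8}\Lambda$.

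Any kernel with $\|\kappa\|_\HS\lesssim N^{-1/2}$ can be split as
\begin{equation}\label{split}
\kappa_{jl}=\kappa^l_j+r_l/V,\qquad r:=\kappa^tv,\qquad\kappa^l\cdot v=0,\qquad\|r\|_2^2+N\sum_l\|\kappa^l\|_2^2\lesssim1 .
\end{equation}
By \eqref{adm} this applies to $\E w_{jl}h_{jl}$ and $\E w_{jl}\bar h_{jl}$. Deleting the diagonal of such a kernel changes $v\cdot\kappa v$ by $O(1)$.

\begin{lemma}[Contractions]\label{lem:bil}
Assume \eqref{ind}. Let $X=W_1^{1/2}\hat XW_2^{1/2}$ and $Y=W_3^{1/2}\hat YW_4^{1/2}$ with $W_1,\dots,W_4\in\{W,\overline W\}$. Let $\kappa$ be deterministic with $\|\kappa\|_\HS\lesssim N^{-1/2}$. Assume $|v\cdot\kappa v|\lesssim1$ if both pairs $(W_2,W_3)$ and $(W_4,W_1)$ are of direct type, and $|v\cdot\kappa v|\lesssim\mu^{1/2}$ otherwise. Then
\[
\sum_{j,l}\kappa_{jl}X_{lj}Y_{jl}\prec\Lambda\|\hat X\|\min\big\{\|\hat Y\|,K^{-1/2}\|\hat Y\|_\HS\big\}.
\]
\end{lemma}

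\begin{proof}
After transposing, we may assume that $(W_4,W_1)$ is crossed if either pair is. The first part of \eqref{split} contributes
\[
\sum_l(X\kappa^lY)_{ll}\prec\Lambda\|\hat X\|\sum_l\|\kappa^l\|_2\,\|\hat YW_4^{1/2}e_l\|_2\lesssim\Lambda\|\hat X\|\,N^{-1/2}\|\hat YW_4^{1/2}\|_\HS .
\]
The second contributes $V^{-1}\Tr(rXY)$. By assumption $\|W_4^{1/2}rW_1^{1/2}\|_\HS\prec\Lambda$, so this term is $\prec\Lambda\|\hat X\|N^{-1}\|W_2^{1/2}W_3^{1/2}\hat Y\|_\HS$. Now use $\|W\|\le N/K$ and $\Tr W\prec N$.
\end{proof}

Let $\partial_{ab}$ be the derivative in $h_{ab}$, with $h_{ab}$ and $h_{ba}$ regarded as independent variables. For $w$ as in Lemma \ref{lem:solve}, put $\mathcal D_{jl}=\sum_{a,b}\E[w_{jl}h_{ab}]\partial_{ab}$ and
\[
\underline{\Tr wX}:=\Tr wX-\sum_{j,l}\mathcal D_{jl}X_{lj}.
\]

\begin{lemma}[Fluctuations]\label{lem:fluct}
Let $Z$ and the entries of $X$ be polynomials in resolvent entries, with $Z=\underline{\Tr wX}+O_\prec(\mathsf e)$. Suppose that the entries of $X$ and all their derivatives are $\prec\mathsf z/K$, and that all derivatives of $Z$ of positive order are $\prec\mathsf z$. Suppose also that $\sum X_{lj}\mathcal D_{jl}Z$ and $\sum X_{lj}\mathcal D_{jl}\bar Z$ are $\prec K^{-1/2}\mathsf z^2$. Then $Z\prec\mathsf e+K^{-1/4}\mathsf z$.
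\end{lemma}

\begin{proof}
Expand $\E[\underline{\Tr wX}\,Z^{r-1}\bar Z^r]$ in cumulants. We omit factors $N^\eps$. The terms with one derivative that are not cancelled are at most $K^{-1/2}\mathsf z^2\E|Z|^{2r-2}$. Consider a term with $k\ge2$ derivatives, in which $s\le k$ of the factors $Z,\bar Z$ are differentiated. Since $\sum\|w_{jl}\|_{L^2}\lesssim N$, it is at most
\[
N^{1-k/2}K^{-1}\mathsf z^{s+1}\E|Z|^{2r-1-s}\le(K^{-1/3}\mathsf z)^{s+1}\E|Z|^{2r-1-s}.
\]
Young's inequality and Markov's inequality conclude the proof.
\end{proof}

\textsc{Step 1: one resolvent.} Let $a\cdot v=0$, $\|a\|_2=1$, $z=\tau+\ii\eta$ and $Z=a\cdot g(z)$. Lemma \ref{lem:solve} gives $a=(S-m^{-2})(mp)$ and $w=pH$. From $HG=1+zG$ and the QVE,
\[
\underline{\Tr wG}=Z+\ii\eta\sum_jp_jG_{jj}+\sum_{j,l}p_js_{jl}g_jg_l+\sum_{j\ne l}p_jt_{jl}G_{lj}^2 .
\]
The first sum is $\prec\eta\sqrt N$. The second is $\prec K^{-1/2}\Lambda(N\eta)^{1/2}$ by \eqref{split} and \eqref{ind}. The third is $\prec\Lambda$ by Lemma \ref{lem:bil}, because $|G|\le W$. The gradient of $Z$ consists of entries of $-GaG=W^{1/2}\hat YW^{1/2}$, where $\|\hat Y\|_\HS\prec\Lambda$. Higher derivatives are sums of products of one such entry with entries of $G$. By Lemma \ref{lem:bil}, Lemma \ref{lem:fluct} applies with $\mathsf z=\Lambda$. Since $N\eta\ge K$, we conclude for general $a$ that
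\begin{equation}\label{one}
a\cdot g(z)\prec K^{-1/2}\big(\Lambda(N\eta)^{1/2}\|a\|_2+|a\cdot v|\big).
\end{equation}

\textsc{Step 2: two resolvents.} Let $|a|_\#\le1$, $G_1=(H_\#-z_1)^{-1}$ and $G_2=G(z_2)$. Let $\eta=\max_k|\Im z_k|$, and write $m_k+g^k$ for the diagonal of $G_k$. Put
\[
X=G_1aG_2,\qquad Z=\Tr\bar aX .
\]
One of the two resolvents has norm at most $1/\eta$. Hence, for deterministic vectors $u$,
\begin{equation}\label{TruX}
\Tr uX\prec\Lambda\min\big\{\eta^{-1/2}\|u\|_2,\Lambda|u|_\#\big\},\qquad\frac{\Tr X}N\prec\min\Big\{\frac\Lambda{(N\eta)^{1/2}},\frac{\Lambda^2}{\mu_\#^{1/2}}\Big\}.
\end{equation}
Apply Lemma \ref{lem:solve} to $b=\bar a$. Using $(H_\#-z_1)X=aG_2$, $X(H-z_2)=G_1a$ and the QVE, we find
\begin{align*}
\underline{\Tr wX}=Z&-\frac\lambda N\Tr X+\Tr\big((z_1-\tau)p+(z_2-\tau)p'\big)X+a\cdot(q+pg^2+p'g^1)\\
&+\sum_{j,l}X_{jj}\Big(\E[w_{jl}(H_\#)_{lj}]\,g^1_l+\E[w_{lj}h_{jl}]\,g^2_l\Big)\\
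&+\sum_{j\ne l}X_{lj}\Big(\E[w_{jl}(H_\#)_{jl}]\,(G_1)_{lj}+\E[w_{jl}h_{jl}]\,(G_2)_{lj}\Big).
\end{align*}
The error terms in the first line are $\prec\Lambda$. This follows from \eqref{one}, \eqref{TruX} and the form of $p,p',q$, which implies $\|p\|_2+\|p'\|_2\lesssim\eta^{-1/2}$.

In the second line both kernels satisfy $|v\cdot\kappa v|\lesssim\mu_\#^{1/2}$. By \eqref{split}, \eqref{one} and \eqref{TruX}, each contributes
\[
\sum_lg_l\Tr\kappa^lX+\frac{\Tr X}V\,r\cdot g\prec K^{-1/2}\Lambda^2 .
\]

For the third line, and for the hypothesis of Lemma \ref{lem:fluct}, we use Lemma \ref{lem:bil}. There $X$ is contracted with a resolvent or with a gradient term of $Z$ or $\bar Z$. Up to transposition and conjugation, these terms are $G_1aG_2\bar aG_1$ and $G_2\bar aG_1aG_2$, and they have $\|\hat Y\|_\HS\prec\Lambda^2$. All these matrices carry the same weight at both ends. If $\#=\cc$, then $X$ carries different weights at its ends, so one pair is crossed. If $\#=\dd$, then the kernel $\E w_{jl}\bar h_{jl}$ comes with two direct pairs and $\E w_{jl}h_{jl}$ with two crossed pairs. In every case \eqref{adm} is the required bound on the kernel. Since $\|\hat X\|_\HS\prec\Lambda$, the third line is $\prec K^{-1/2}\Lambda^2$, and Lemma \ref{lem:fluct} applies with $\mathsf z=\Lambda^2$. Therefore $Z\prec K^{-1/4}\Lambda^2$.

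\textsc{Step 3: conclusion.} We have $Q_\#(a)^2=\Tr W_\#aW\bar a$. Apply \eqref{dyadic} with $\eta_1=1/K$ to each weight in turn. The constant terms contribute $O_\prec(K)$, and the others are linear combinations of quantities $Z$. Thus $Q_\#(a)\prec K^{-1/8}\Lambda|a|_\#$. After finitely many iterations, \eqref{ind} and \eqref{one} hold with $\Lambda=K$. This proves \eqref{ethd}.

A change of gauge replaces $a$ in $Q_\cc$ by $ae$ or $a\bar e$, where $|e_j|=1$ and $\cE_\cc(e)$ is comparable to the value of $\E\|\bar H-\sigma H\|_\HS^2$ in the new gauge. We have $|ae|_\cc\lesssim(N/\mu)^{1/2}\|a\|_2$ and $|ae|_\cc\lesssim(1+\|e^\circ\|_2)|a|_\dd$, and likewise for $\bar e$. Together with \eqref{coerc} this proves \eqref{ethc}.\qed

\section{Reduction to a bordered matrix}

We write $X\tl Y$ if $X\prec N^{C\omega}Y$ for an absolute constant $C$. In bounds on derivatives, $C$ may grow linearly with the order. The exponent $\omega$ is always taken small enough.

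\subsection{Regularized eigenvalues and interpolation}

Following the idea of \cite{LLM}, we replace eigenvalues by smooth functions of $H$. Let $\eta_*=N^{-1-\omega}$. Let $\chi$ be a smooth monotone function that equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. Put
\[
\mathcal N(x)=\sum_k\Big(\frac12+\frac1\pi\arctan\frac{x-\lambda_k}{\eta_*}\Big),\qquad\tilde\lambda_k=\tau-\eta_0+\int_{\tau-\eta_0}^{\tau+\eta_0}\chi(k-\mathcal N(x))\,\dd x .
\]
Let $\Phi$ be the observable in $\mathcal G_F$ with $\lambda_k$ replaced by $\tilde\lambda_k$. The index $i(\tau)$ and the factor $\rho(\tau)$ in $\Phi$ are always those of the original matrix.

Suppose $\lambda_k-\tau\prec1/N$. By rigidity, w.o.p.\ we have $\mathcal N(x)\le k-1+o(1)$ for $x\le\lambda_k-N^{-1-\omega/2}$ and $\mathcal N(x)\ge k-o(1)$ for $x\ge\lambda_k+N^{-1-\omega/2}$. Hence $|\tilde\lambda_k-\lambda_k|\le N^{-1-\omega/2}$, and replacing the observable by $\Phi$ costs $O(N^{-\omega/2})$. On the same event $\Phi(H+x)$ is constant for small real $x$.

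We have $\partial_{ij}\mathcal N=-\pi^{-1}(\Im G)_{ji}$ and $\partial_{ij}\partial_{ji}\mathcal N=\pi^{-1}\Im(G_{ii}G_{jj})$. Thus each derivative of $\Phi$ is an integral, against a deterministic measure of mass $\tl1$, of products of resolvent entries and a factor $\Theta$. Here $\Theta$ is a bounded function of the spectrum, made of derivatives of $F$ and $\chi$, and its own derivatives have the same structure.

In this section $G$ and $G'$ denote resolvents at points $x\pm\ii\eta_*$ with $|x-\tau|\le\eta_0$. They satisfy $|G|\lesssim K^2W$. Therefore their entries and all derivatives of $\Phi$ are $\tl1$, and
\begin{equation}\label{micro}
\begin{gathered}
(GaG')_{kl}\tl Q_\dd(a),\qquad(G^taG')_{kl}\tl Q_\cc(a),\qquad\sum_ja_j(G_{jj}-\Re m_j)\tl|a|_\dd,\\
\Tr GaG'b\tl Q_\dd(a)Q_\dd(b),\qquad\Tr G^taG'b\tl Q_\cc(a)Q_\cc(\bar b).
\end{gathered}
\end{equation}
The third bound follows from \eqref{ethd}, the resolvent identity, and the fourth bound with $b=\one$.

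We interpolate along paths $H(\theta)$ of matrices satisfying (A)--(D). Their entries are linear combinations of fixed random variables with coefficients $1$, $\cos\theta$ and $\sin\theta$. On all our paths $\|v_\theta-v\|_2\lesssim1$, so the norm $|\cdot|_\dd$ may be computed with the original $v$.

\begin{lemma}[Interpolation]\label{lem:int}
Let $\Psi$ be a functional of the above type whose derivatives are all $\tl1$. Then
\[
\frac{\dd}{\dd\theta}\E\Psi-\frac12\sum_{i,j}\dot s_{ij}\E\partial_{ij}\partial_{ji}\Psi-\frac12\sum_{i\ne j}\dot t_{ij}\E\partial_{ij}^2\Psi\ \tl\ \frac1N\sum_{i,j}\|\dot h_{ij}\|_{L^2}.
\]
For $\Psi=\Phi$, the terms with $i\ne j$ on the right carry an additional factor $N^{-1/2}$.
\end{lemma}

\begin{proof}
The first claim is the cumulant expansion of $\sum\E[\dot h_{ij}\partial_{ij}\Psi]$. For the second, we must show $\E\Psi\tl N^{-1/2}$ when $\Psi$ is a third derivative of $\Phi$ in $h_{ij},h_{ji}$. Changing the sign of row and column $i$ preserves $\Phi$ and changes the sign of $\Psi$. The path $\cos\theta\,h_{il}-\sin\theta\,h'_{il}$, $l\ne i$, with an independent copy $h'$, connects the two laws and keeps all covariances fixed. The first claim thus gives $2\E\Psi\tl N^{-1/2}$.
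\end{proof}

\subsection{Moving the symmetry breaking into a few rows}

We call $H$ \emph{nearly symmetric} with sign $\sigma$ if $\E\|\bar H-\sigma H\|_\HS^2\lesssim K$ in the given gauge and, when $\sigma=-$, also $N|\tau|\lesssim K$. By Lemma \ref{lem:stab}(ii) this is the sign used in Proposition \ref{prop:eth}. Hence $Q_\dd(a)+Q_\cc(a)\tl|a|_\dd$ for such matrices. Put $\eps_1=N^{-1/10}$.

\begin{lemma}[Two equivalent rows]\label{lem:rows}
Let $H$ be nearly symmetric, and let $i\ne k$ satisfy $|m_i-m_k|+|(Tv)_i-(Tv)_k|\lesssim\eps_1$. Define $\hat H$ by setting the $2\times2$ block $\{i,k\}$ to zero and replacing $h_{ij}$ and $h_{kj}$, $j\ne i,k$, by independent Gaussians with the covariance of $h_{ij}$. Let
\[
\Psi=\Theta\,G_{ab}G'_{a'b'}\qquad\text{or}\qquad\Psi=\Theta\,(G^tuG')_{aa},
\]
with all indices in $\{i,k\}$ and $|u|_\dd\le1$. Then $\E\Psi(H)-\E\Psi(\hat H)\tl\eps_1$.
\end{lemma}

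\begin{proof}
Interpolate the two rows by $\cos\theta\,h+\sin\theta\,\hat h$. By the QVE, $(S_\theta-S)m$ is $O(\eps_1)$ at $k$ and $O(1/N)$ elsewhere, so Lemma \ref{lem:stab}(iii) applies. By \eqref{micro} all derivatives of $\Psi$ are $\tl1$. The error in Lemma \ref{lem:int} is therefore $\tl N^{-1/2}$, and the $2\times2$ block contributes $\tl1/N$.

The only other covariances that change are in row and column $k$. The vectors $(\dot s_{kj})_j$ and $(\dot t_{kj})_j$ have $|\cdot|_\dd$-norm $O(\eps_1)$, and $\sum_j\dot s_{kj}\Re m_j=O(\eps_1)$. After two derivatives in $h_{kj},h_{jk}$, the index $j$ occurs twice. If it occurs in $G_{jj}$, the coefficient is $\dot s_{kj}$, and we use the third bound of \eqref{micro}. If it occurs in $(G^tuG')_{jj}$, we use the last bound. Otherwise it occurs in two different factors, each an entry of a resolvent or of $G^tuG'$. The sum over $j$ then places the coefficient vector between two weights $W^{1/2}$ or $\overline W^{1/2}$, and is controlled by its overlap $Q_\dd$ or $Q_\cc$. In each case the sum is $\tl\eps_1$.
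\end{proof}

The law of $\hat H$ is invariant under real orthogonal transformations of the $(i,k)$-plane, and so is $\Theta$. We use this below.

Let $H$ be nearly symmetric. Write $h_{ij}=\iota(x_{ij}+\ii y_{ij})$ with real $x_{ij},y_{ij}$, where $\iota=1$ if $\sigma=+$ and $\iota=\ii$ if $\sigma=-$. Assume that
\begin{equation}\label{div}
\sum_jv_j\,\E x_{ij}y_{ij}=0\qquad\text{for all }i .
\end{equation}
In a minimizing gauge this is the Euler--Lagrange equation. Let $\zeta=K^{-C_1}$, where $C_1$ is a large absolute constant. We divide the indices into three sets.
\begin{itemize}
\item $\cS_1$ is a set of $O(K/\zeta)$ indices outside which $b_i=\sum_jv_j\E y_{ij}^2\lesssim\zeta$.
\item $\cS_2$ consists of $\ell_2$ further indices with $b_i\lesssim K/N$, where
\begin{equation}\label{ell2}
2\ell_2\zeta=\gamma+O(\zeta),\qquad\gamma:=\sum_{i,j\notin\cS_1}v_iv_j\E y_{ij}^2 .
\end{equation}
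\item $\cO$ is the complement of $\cS:=\cS_1\cup\cS_2$.
\end{itemize}
Thus $\ell:=|\cS|\lesssim K/\zeta$ is a small power of $N$. Put $\gamma_0=\sum_{i\in\cO}v_i^2\E y_{ii}^2$, which vanishes if $\sigma=+$. For $\theta\in[0,\pi/2]$ define
\begin{equation}\label{path}
\begin{aligned}
h_{ij}(\theta)&=\iota\big(x_{ij}+\ii\cos\theta\,y_{ij}+\sin\theta\,x'_{ij}\big),&&i<j\text{ in }\cO,\\
h_{ii}(\theta)&=\iota\big(x_{ii}+\ii\cos\theta\,y_{ii}\big),&&i\in\cO,\\
h_{pj}(\theta)&=\cos\theta\,h_{pj}+\iota\sin\theta\,(x'_{pj}+\ii y'_{pj}),&&p\in\cS_2,\ j\in\cO,
\end{aligned}
\end{equation}
and leave the other independent entries unchanged. The primed variables are independent centered real Gaussians with variances
\[
\E x_{ij}'^2=\E y_{ij}^2+\frac{\gamma_0}{V^2},\qquad\E x_{pj}'^2=(1-\beta_p)s_{pj},\qquad\E y_{pj}'^2=\beta_ps_{pj},\qquad\beta_p:=\frac{\zeta|m_p|^2}{v_p^2}.
\]
The $\cO\times\cO$ block of $H(\pi/2)$ is real if $\sigma=+$ and purely imaginary if $\sigma=-$. Along the path, $S$ changes by $O(1/N)$ in $\ell^\infty\to\ell^\infty$ norm. By Lemma \ref{lem:stab}(iii) and \eqref{index}, every $H(\theta)$ satisfies (A)--(D), is nearly symmetric, and has $\lambda_{i(\tau)}-\tau\prec1/N$.

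\begin{proposition}[Moving the symmetry breaking]\label{prop:move}
If $C_1$ is large enough, then
\[
\E\Phi(H(\pi/2))=\E\Phi(H)+O(N^{-\omega}).
\]
\end{proposition}

\begin{proof}
Fix $\theta$. The error in Lemma \ref{lem:int} is $\tl N^{-1/2}$. Divide the indices into $O(\eps_1^{-4})$ classes, according to the cube of side $\eps_1$ that contains $(m_i,(T_\theta v)_i)\in\mathbb C^2$. Call a class \emph{large} if it has at least $\eps_1^6N$ elements. The other classes contain $O(\eps_1^2N)$ indices in total. If $i$ lies in a large class $\mathcal C$, then
\begin{equation}\label{class}
\big|\one_{\mathcal C}/|\mathcal C|-v_i\one/V\big|_\dd\lesssim\eps_1 .
\end{equation}

\textsc{Step 1: the diagonal.} This step is needed only for $\sigma=-$. A rotation by $\pi/4$ in the $(i,k)$-plane turns $\partial_{ii}-\partial_{kk}$ into $\pm(\partial_{ik}+\partial_{ki})$. Thus, for $i\ne k$ in one class, Lemma \ref{lem:rows} shows that
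\[
\E\partial_{ii}^2\Phi,\qquad\E\partial_{kk}^2\Phi,\qquad\E\big[\partial_{ii}\partial_{kk}+\tfrac12(\partial_{ik}+\partial_{ki})^2\big]\Phi
\]
agree up to errors $\tl\eps_1$. Average over the pairs in a large class, and use \eqref{class}, \eqref{micro} and $\Re m=O(K/N)$. For $i$ in a large class we get
\[
\E\partial_{ii}^2\Phi-\frac{v_i^2}{V^2}\sum_{k,l}\E\big[\partial_{kk}\partial_{ll}+\partial_{kl}\partial_{lk}+\partial_{kl}^2\big]\Phi\tl\eps_1 .
\]
Multiply by $\dot s_{ii}=-s_{ii}\sin2\theta$ and sum over $i\in\cO$. The small classes contribute $\tl\eps_1^2$. The first term in the bracket sums to the second derivative of $\Phi(H+x)$, which vanishes w.o.p. The second cancels against the off-diagonal terms $\dot s_{kl}=\gamma_0V^{-2}\sin2\theta$, up to an error $\tl(\ell+1)/N$. The third has the same form as the terms with $\dot t$.

For either sign it therefore remains to bound $\sum_{i,j}\Delta_{ij}\E\partial_{ij}^2\Phi$, where
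\[
\Delta_{ij}:=\dot t_{ij}\one_{i\ne j}-\gamma_0V^{-2}\sin2\theta .
\]

\textsc{Step 2: the kernel.} From \eqref{path},
\begin{align*}
\sigma\dot t_{ij}&=\sin2\theta\,\big(2\E y_{ij}^2+\gamma_0V^{-2}\big)-2\ii\sin\theta\,\E x_{ij}y_{ij},&&i\ne j\text{ in }\cO,\\
\sigma\dot t_{pj}&=\sin2\theta\,\big(s_{pj}-\sigma t_{pj}-2\beta_ps_{pj}\big),&&p\in\cS_2,\ j\in\cO .
\end{align*}
Hence $\|\Delta\|_\HS^2\lesssim K/N$. By \eqref{div}, $(\Delta v)_i$ is $O(b_i+(\ell+1)/N)$ on $\cO$. It is $O(\zeta)$ on $\cS_2$ and $O(1/N)$ on $\cS_1$. Thus $\|\Delta v\|_2^2\lesssim K\zeta$. Since $\Delta$ is Hermitian, only its real part contributes to $v\cdot\Delta v$, and \eqref{ell2} gives
\[
v\cdot\Delta v=\sigma\sin2\theta\,(2\gamma-4\ell_2\zeta)+O(\zeta)=O(\zeta).
\]
We must estimate expressions $\sum\Delta_{ij}\E[\Theta G_{ji}G'_{ji}]$. Write
\[
\Delta=\Delta^\circ+\frac{(\Delta v)\one^t+\one(v^t\Delta)}V-\frac{v\cdot\Delta v}{V^2}\one\one^t .
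\]
By the last bound in \eqref{micro}, the rank one terms contribute $\tl\zeta^{1/2}$. The rows $u_i$ of $\Delta^\circ$ satisfy
\[
u_i\cdot v=0,\qquad\sum_iv_iu_i=0,\qquad\sum_i\|u_i\|_2^2\lesssim K/N,\qquad\sum_i|u_i(i)|\tl N^{-1/2}.
\]

\textsc{Step 3: exchanging rows.} The contribution of $\Delta^\circ$ is $\sum_i\mathsf f_i(u_i)$, where $\mathsf f_i(u)=\E[\Theta(G^tuG')_{ii}]$. The bound $\mathsf f_i(u_i)\tl\|u_i\|_2$ from \eqref{micro} only shows that this sum is $\tl1$. It does show that the small classes contribute $\tl\eps_1$.

For $i\ne k$ in one class, Lemma \ref{lem:rows} and the transposition of $i$ and $k$ give
\[
\mathsf f_i(u_i)-\mathsf f_k(u_i)\tl\eps_1\|u_i\|_2+|u_i(i)|+|u_i(k)| .
\]
Average over $k$ in a large class, and use \eqref{class} and \eqref{micro}. With $\mathsf f:=V^{-1}\sum_k\mathsf f_k$ we obtain
\[
\mathsf f_i(u_i)-v_i\mathsf f(u_i)\tl\eps_1\|u_i\|_2+|u_i(i)| .
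\]
By linearity $\sum_iv_i\mathsf f(u_i)=0$, so $\sum_i\mathsf f_i(u_i)\tl\eps_1$. Altogether $\frac{\dd}{\dd\theta}\E\Phi\tl\zeta^{1/2}+\eps_1$. The exponent hidden in $\tl$ does not depend on $C_1$, and the claim follows.
\end{proof}

\subsection{Adding a Gaussian component}

By the \emph{antisymmetric ensemble} we mean $H^\beta$ with $\beta=0$.

\begin{lemma}[Gaussian component]\label{lem:gauss}
Consider one of the following situations.
\begin{itemize}
\item[(a)] $\mu\ge N^\delta$ with $0<\delta\le1$, $\cO$ is the set of all indices, $t=N^{\delta/4-1}$, and $\omega$ is small compared with $\delta$.
\item[(b)] The matrix is $H(\pi/2)$ from \eqref{path}, and $t=N^{-3/4}$.
\end{itemize}
At a cost $O(N^{-c})$ in $\E\Phi$, the $\cO\times\cO$ block can be replaced by $X=X'+\sqrt{ct}\,X_G$. Here $X_G$ is an independent GUE matrix in case (a). In case (b), $X'$ is real and $X_G$ is a GOE matrix if $\sigma=+$, while $X'$ is purely imaginary and $X_G$ is antisymmetric if $\sigma=-$. The matrices $X$ and $X'$ satisfy \emph{(A)--(D)}, with solutions $m+O(N^{-3/4})$. The relation $\lambda_{i(\tau)}-\tau\prec1/N$ is preserved.
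\end{lemma}

\begin{proof}
In this proof $S$ and $v$ are restricted to $\cO$. Let $g$ be a Gaussian Wigner-type matrix with variances $s^g_{ij}=(Sv)_i(Sv)_j/(v\cdot Sv)\sim1/N$. In case (a) its off-diagonal entries are circularly symmetric. In case (b) it is real, or purely imaginary with the diagonal omitted. Use the path $\cos\theta\,h+\sin\theta\,g$ on $\cO\times\cO$, for $0\le\theta\le\sqrt t$.

We have $\dot s_{ij},\dot t_{ij}=O(\theta/N)$ and $(\dot Sv)_i=O(\theta/N)$. Lemma \ref{lem:stab}(iii) gives $m_\theta=m+O(t)$. By \eqref{index}, $N\int_{-\infty}^\tau\rho$ changes by $O(Nt^2+t)=o(1)$.

The error in Lemma \ref{lem:int} integrates to $\tl\sqrt t$. The terms with $\dot s$ contain either $G_{ij}G'_{ji}$ or $\Im(G_{ii}G_{jj})$. By the symmetry of $\dot S$, the latter may be replaced by $2\Re G_{ii}\Im G_{jj}$. By \eqref{micro} these terms are $\tl\sum_i|(\dot s_{ij})_j|_\dd\lesssim\theta\sqrt N$. In case (b) we have $\dot t_{ij}=\sigma\dot s_{ij}$, and the same bound holds for the terms with $\dot t$. In case (a), $\Gamma_\pm$ decrease at most by a constant factor along the path, so by \eqref{ethc} these terms are $\tl\theta N^{1-\delta/2}$. Integration in $\theta$ gives the claimed cost. Finally, $\sin(\sqrt t)\,g$ contains $\sqrt{ct}\,X_G$ as an independent summand.
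\end{proof}

\section{The spectrum of a bordered matrix}

Let $M=2N$. Lift the eigenangles of the circular ensemble COE$(M)$ or CUE$(M)$ to an increasing sequence $(\theta_k)_{k\in\mathbb Z}$, giving the label $0$ to a uniformly chosen eigenvalue. We call $Y_k=M(\theta_k-\theta_0)/2\pi$ the \emph{COE} or \emph{CUE points}. The next result is proved in the appendix.

\begin{proposition}[Relaxation]\label{prop:relax}
Let $0<\xi\le1/4$ and $t\sim N^{\xi-1}$. Let $X=X'+\sqrt t\,X_G$ have dimension $N$, where $X'$ satisfies \emph{(A)--(D)} at $\tau$ with density $\rho$. There is $c=c(\xi)>0$ such that the following holds.
\begin{itemize}
\item[(i)] Let $X'$ be real and $X_G$ a GOE matrix, or let $X_G$ be a GUE matrix. If $\lambda_i(X)-\tau\prec N^{-1/2}$, then $(N\rho(\tau)(\lambda_{i+j}(X)-\lambda_i(X)))_{|j|\le N^c}$ is close to the COE or CUE points, respectively.
\item[(ii)] Let $\xi=1/4$ and $\tau=0$. Let $X'$ be purely imaginary and $X_G$ antisymmetric. Then the first $N^c$ positive eigenvalues of $N\rho(0)X$ are close to those of $NX_G/\pi$.
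\end{itemize}
\end{proposition}

Let $R=\lfloor N^{c_1}\rfloor$ and $R_0=R^{1/10}$. Here $c_1$ is a sufficiently small absolute constant, in particular smaller than the exponents in Proposition \ref{prop:relax} for $\xi=1/4$. We now fix $\omega$ so small that $\ell+K/\zeta\le R_0^{1/3}$.

Let parameters $\beta_p\in[0,1]$ and $B_p\in\mathbb R$, $1\le p\le\ell$, be given. The \emph{model pencil} is
\begin{equation}\label{pencil}
\cH(x)=\begin{pmatrix}\diag(Y_k)-x&\Xi\\\Xi^*&\diag(B_p)\end{pmatrix},\qquad\Xi_{kp}=\frac{\sqrt{1-\beta_p}\,g_{kp}+\ii\sqrt{\beta_p}\,g'_{kp}}{\sqrt\pi},\qquad|k|\le R .
\end{equation}
If $\sigma=+$, the $Y_k$ are the COE points and $g,g'$ are independent arrays of standard real Gaussians. If $\sigma=-$, the $Y_k=-Y_{-k}$ are the middle eigenvalues of the antisymmetric ensemble of dimension $N-\ell$, multiplied by $N/\pi$. The index $k=0$ is then present only if $N-\ell$ is odd, and $g,g'$ are standard complex Gaussian arrays subject to $g_{-k,p}=\bar g_{kp}$ and $g'_{-k,p}=\bar g'_{kp}$.

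Let $n_-$ denote the number of negative eigenvalues. The \emph{points of the pencil} are
\[
x_j=\inf\{x:n_-(\cH(x))>R+j\}.
\]
By interlacing and rigidity, $|x_j|\le R_0/2$ w.o.p.\ for $|j|\le R_0^{1/2}$.

\begin{lemma}[Stability of the pencil]\label{lem:pencil}
The following holds w.o.p. If $|x|\le R_0$ and $\cH'$ is Hermitian with $\|\cH'-\cH(x)\|\le R^{-1/3}$, then
\[
n_-(\cH(x-R^{-1/10}))\le n_-(\cH')\le n_-(\cH(x+R^{-1/10})).
\]
\end{lemma}

\begin{proof}
The rows $|k|\le R_0$ of $\Xi$ have Gram matrix $(2R_0/\pi)\delta_{pq}+O_\prec(R_0^{1/2})$, which is at least the identity. Hence $(Y-x')\phi+\Xi\chi=0$ with $|x'|\le2R_0$ implies $\|\chi\|_2\le4R_0\|\phi\|_2$. Consider the path $\cH(x-(1-s)R^{-1/10})+sR^{-1/3}$, $s\in[0,1]$. On a null vector $(\phi,\chi)$ its derivative is
\[
-R^{-1/10}\|\phi\|_2^2+R^{-1/3}\big(\|\phi\|_2^2+\|\chi\|_2^2\big)<0 .
\]
So $n_-$ does not decrease along the path, and the endpoint is $\ge\cH'$. This proves the first inequality. The second is symmetric.
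\end{proof}

\begin{proposition}[Bordered matrices]\label{prop:border}
Let $H''$ be the matrix produced by Proposition \ref{prop:move} and Lemma \ref{lem:gauss}(b). For $p\in\cS$ put $B_p=\Re m_p/v_p$, and for $p\in\cS_1$ put $\beta_p=b_p/(Sv)_p$. Then, with $i=i(\tau)$,
\[
\big(N\rho(\tau)(\lambda_{i+j}(H'')-\lambda_i(H''))\big)_{j=1}^n\quad\text{is close to}\quad(x_{j_0+j}-x_{j_0})_{j=1}^n .
\]
Here $j_0=0$ if $\sigma=+$. If $\sigma=-$, then $j_0=O(K+\ell)$ depends only on $i$, $N$ and $\ell$. The parameters $\beta_p,B_p$ may be changed by $O(N^{-1/2})$.
\end{proposition}

\begin{proof}
Let $X$ be the $\cO\times\cO$ block, and let $h_p\in\mathbb C^{\cO}$, $p\in\cS$, be the bordering columns. Relabel the eigenvalues $e_k$ and eigenvectors $u_k$ of $X$ as follows. If $\sigma=+$, then $e_0=\lambda_i(X)$ and the $u_k$ are real. If $\sigma=-$, then $e_{-k}=-e_k$, $u_{-k}=\bar u_k$, and we put $e_0=0$. In both cases $e_0-\tau\prec(K+\ell)/N$; for $\sigma=+$ this follows from interlacing.

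Let $\rho=\rho(\tau)$ and $e=e_0+x/(N\rho)$ with $|x|\le R_0$. Eliminate the eigenvectors with $|k|>R$ from $H''-e$ by a Schur complement. Then rescale the remaining rows and columns by $(N\rho)^{1/2}$ and $(Sv)_p^{-1/2}$. We obtain a matrix $\cH'(x)$ with blocks
\[
N\rho(e_k-e_0)-x,\qquad\Big(\frac{N\rho}{(Sv)_p}\Big)^{1/2}u_k^*h_p,\qquad\frac{h_{pq}-e\delta_{pq}-h_p^*G_{\rm far}h_q}{((Sv)_p(Sv)_q)^{1/2}},
\]
where $G_{\rm far}=\sum_{|k|>R}u_ku_k^*/(e_k-e)$. Inertia is additive, so the number of eigenvalues of $H''$ below $e$ is $\#\{k<-R\}+n_-(\cH'(x))$. By Lemma \ref{lem:pencil} it suffices to couple $\cH'$ with $\cH$ up to $R^{-1/3}$, outside an event of probability $N^{-c}$. Proposition \ref{prop:relax} does this for the first block.

For the second block, \eqref{ethd} applied to $X$ gives, for $\|a\|_\infty\lesssim1/N$ and $|k|,|l|\le R$,
\[
N\rho\,\langle u_k,au_l\rangle=\delta_{kl}\,a\cdot v/\pi+O_\prec(KRN^{-1/2}).
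\]
We apply this to the variances and covariances of $x_{jp}$ and $y_{jp}$, and use \eqref{div}. Conditionally on $X$, the second block divided by $\iota$ then has the covariance of $\Xi$, up to $O_\prec(KRN^{-1/2})$. The factor $\iota$ is removed by a unitary conjugation. The block is a sum of at most $N\ell$ independent centered vectors of norm $\prec(R/N)^{1/2}$, because $u_k(j)\prec N^{-1/2}$ by \eqref{LL}.

Yurinskii's coupling \cite[Chapter 10, Theorem 10]{Po} states that a sum of independent centered vectors $\xi_j\in\mathbb R^d$ is within $3\eps$ of a Gaussian vector with the same covariance, except with probability $Cb(1+|\log b|/d)$, where $b=d\eps^{-3}\sum_j\E\|\xi_j\|_2^3$. We take $\eps=1/R$, and then adjust the covariance using $\|\Sigma^{1/2}-\Sigma'^{1/2}\|\le\|\Sigma-\Sigma'\|^{1/2}$. For small $c_1$ this couples the second block up to $O(1/R)$ with an array $\Xi$ independent of $X$.

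For the third block, the standard large deviation bounds for quadratic forms \cite{EY} give
\[
h_p^*G_{\rm far}h_q-\delta_{pq}\Tr(aG_{\rm far})\prec N^{-1}\|G_{\rm far}\|_\HS\prec R^{-1/2},\qquad a_j:=s_{pj}.
\]
A net makes this uniform in $x$. Let $\eta=R/N$ and write $G_{\rm far}-\Re(X-e-\ii\eta)^{-1}=f(X)$. The function $f$ has total variation $O(1/\eta)$ and satisfies $|f(\lambda)|\lesssim\eta^2(|\lambda-e|+\eta)^{-3}$. By rigidity it is odd around $e$, except on a set of length $O_\prec(R_0/N)$. Since $\rho_a$ has a Lipschitz density on $I$, \eqref{count} gives $\Tr af(X)\prec R_0/R$. By \eqref{LL},
\[
\Tr(aG_{\rm far})=(S\Re m)_p+O_\prec(R_0/R).
\]
Finally $-\tau-(S\Re m)_p=\Re m_p/|m_p|^2=B_p(Sv)_p$. The third block is therefore $\diag(B_p)+O_\prec(\ell R^{-1/2})$ in norm.
\end{proof}

\section{A solvable circular model}\label{sec:circ}

In this section $\sigma=+$. Let $U$ be a COE$(M)$ matrix. For unit vectors $\xi_p\in\mathbb C^M$ and angles $\alpha_p\in(0,2\pi)$ put
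\[
\Omega=\prod_{p=1}^\ell\big(1+(e^{\ii\alpha_p}-1)\xi_p\xi_p^*\big).
\]
The \emph{gap vector} of $U\Omega$ consists of the distances from a uniformly chosen eigenangle to the next $n$ eigenangles, in units of $2\pi/M$.

\begin{lemma}[Circular realization]\label{lem:circ}
Suppose that, up to entrywise errors $N^{-1/4}$, we have $-\cot(\alpha_p/2)=B_p$, and the Gram matrix of the real vectors $\Re\xi_p,\Im\xi_p$ is $\bigoplus_p\diag(1-\beta_p,\beta_p)$. Then the gap vector of $U\Omega$ is close to $(x_j-x_0)_{j=1}^n$.
\end{lemma}

\begin{proof}
Let $Z$ have columns $\xi_p$. Let $B'$ be the Hermitian matrix with $B'_{pp}=-\cot(\alpha_p/2)$ and $B'_{pq}=\ii\xi_p^*\xi_q$ for $p<q$. Induction on $\ell$ gives $\Omega=1-2\ii Z(B'+\ii Z^*Z)^{-1}Z^*$. Every vector can be written uniquely as $\phi-\ii Z\chi$ with $Z^*\phi+B'\chi=0$, and $\Omega$ maps it to $\phi+\ii Z\chi$. In a real eigenbasis of $U$, this vector is an eigenvector of $U\Omega$ with eigenvalue $e^{\ii\theta}$ exactly when
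\[
\sin\tfrac{\theta_k-\theta}2\ \phi_k+\cos\tfrac{\theta_k-\theta}2\ (Z\chi)_k=0\qquad\text{for all }k .
\]
Put $\theta=\theta_0+2\pi x/M$, denote the rows of $Z$ in this basis by $Z_k$, and eliminate the $\phi_k$ with $|k|>R$. The eigenspace is then isomorphic to the kernel of the matrix $\cH'(x)$ with blocks
\[
\frac M\pi\tan\frac{\pi(Y_k-x)}M,\qquad\Big(\frac M\pi\Big)^{1/2}Z_{kp},\qquad B'-\sum_{|k|>R}\cot\tfrac{\theta_k-\theta}2\ Z_k^*Z_k .
\]
The derivative of $\cH'$ is negative definite on this kernel. So $n_-(\cH'(x))$ jumps at the eigenangles of $U\Omega$ by their multiplicities. By additivity of inertia,
\[
n_-(\cH'(x))-R-1=\max\{k:\theta_k<\theta\}+n_-\Big(B'-\sum_{k\bmod M}\cot\tfrac{\theta_k-\theta}2\ Z_k^*Z_k\Big).
\]
The right side labels the eigenangles of $U\Omega$, and shifting the labels of $U$ shifts these labels equally. Hence label $0$ is given to a uniformly chosen eigenvalue of $U\Omega$.

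It remains to compare $\cH'$ with $\cH$. The first block is $Y_k-x+O_\prec(R^3/M^2)$. The eigenbasis of $U$ is Haar orthogonal and independent of the eigenangles. Thus the $M\times2\ell$ matrix $(\Re Z,\Im Z)$ has the law of $\mathsf G(\mathsf G^t\mathsf G)^{-1/2}\Sigma^{1/2}$, where $\mathsf G$ is standard Gaussian and $\Sigma$ is the Gram matrix. Since $\mathsf G^t\mathsf G/M=1+O_\prec(\ell M^{-1/2})$, the second block is $\Xi+O_\prec(1/R)$. By rigidity,
\[
\frac1M\sum_{|k|>R}\cot\tfrac{\theta_k-\theta}2\prec\frac{R_0}R,\qquad\frac1{M^2}\sum_{|k|>R}\cot^2\tfrac{\theta_k-\theta}2\prec\frac1R .
\]
So the third block is $\diag(B_p)+O_\prec(\ell R^{-1/2})$. Lemma \ref{lem:pencil} concludes the proof.
\end{proof}

\begin{lemma}[One parameter for each row]\label{lem:cong}
If two model pencils have the same values of $\nu_p=4\beta_p(1-\beta_p)/(1+B_p^2)$, then their vectors $(x_j-x_0)_{j=1}^n$ are close.
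\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:circ} with $\xi_p=\sqrt{1-\beta_p}\,e_{2p-1}+\ii\sqrt{\beta_p}\,e_{2p}$. Then $\Omega$ is the direct sum of an identity and of $2\times2$ unitary blocks $\Omega^p$ with $|\Omega^p_{12}-\Omega^p_{21}|=2\sqrt{\nu_p}$.

This number determines a block up to a congruence $\Omega^p\mapsto A\Omega^pA^t$ with unitary $A$. Indeed, after a scalar congruence the block is $A_0\mathsf J$, with $A_0\in SU(2)$ and $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and we may take $\Tr A_0=2\sqrt{\nu_p}$. Congruence by $A\in SU(2)$ conjugates $A_0$, and the trace determines the conjugacy class. Finally, $UA\Omega A^t$ is similar to $A^tUA\,\Omega$, and $A^tUA$ is again a COE matrix.
\end{proof}

\begin{lemma}[Exact solution]\label{lem:exact}
Let $\nu_p\in(0,1]$ and $\varkappa_p=\frac M2(1/\nu_p-1)^{1/2}$. Choose the $\xi_p$ uniformly on the sphere and the $\alpha_p$ with density proportional to $\sin^{M-1}(\alpha/2)e^{-\varkappa_p\alpha}$, all independently. Then the eigenangles of $U\Omega$, in units of $2\pi/M$, form a Pfaffian process. Its kernel is $\mathbf K$ with $\psi=\prod_p(1-\nu_p+\nu_pk^2)$, except that the integrals in \eqref{kernel} are replaced by midpoint sums of mesh $2/M$.
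\end{lemma}

\begin{proof}
Put $\mathsf V(\theta)=\prod_{j<k}\sin\frac{\theta_k-\theta_j}2$. It is proportional to $\det[e^{\ii q\theta_j}]$, where $q$ runs over the half-integers with $|q|<M/2$. The COE density is proportional to
\begin{equation}\label{pfd}
\mathsf V(\theta)\Pf[\epsilon(\theta_j-\theta_k)],\qquad\epsilon(\theta)=\frac1{2\pi}\sum_{q\in\mathbb Z+1/2}\hat\epsilon_qe^{\ii q\theta},
\end{equation}
where $\epsilon$ is a multiple of $\operatorname{sgn}\sin(\theta/2)$, that is, $\hat\epsilon_q\propto1/(\ii q)$.

Multiply by one factor of $\Omega$. Given $\alpha$, the new angles $\theta_j'\in(\theta_j,\theta_{j+1})$ satisfy $\sum_j(\theta_j'-\theta_j)=\alpha$, and their density is a constant times $\mathsf V(\theta')/(\mathsf V(\theta)\sin^{M-1}(\alpha/2))$; see \cite[Section 4.1]{FR} and \cite[Proposition 2]{FZ}. After averaging over $\alpha$, the transition density is proportional to
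\[
\frac{\mathsf V(\theta')}{\mathsf V(\theta)}\,e^{-\varkappa\sum_j(\theta'_j-\theta_j)}\,\one(\text{interlacing})\ \propto\ \frac{\mathsf V(\theta')}{\mathsf V(\theta)}\det[\mathsf w(\theta'_k-\theta_j)],
\]
where $\mathsf w$ is the antiperiodic extension of $e^{-\varkappa\theta}$ from $[0,2\pi)$ (cf.\ \cite{MOW}). To check this, order both configurations in $[0,2\pi)$ and factor out the exponentials. The remaining entries are $1$ or $-e^{-2\pi\varkappa}$. The determinant vanishes unless the configurations interlace. For the two interlacing patterns it equals $(1+e^{-2\pi\varkappa})^{M-1}$ times $1$ or $e^{-2\pi\varkappa}$, as required.

The Fourier coefficients of $\mathsf w$ are proportional to $1/(\varkappa+\ii q)$. By de Bruijn's formula the new density again has the form \eqref{pfd}, with $\hat\epsilon_q$ divided by $\varkappa^2+q^2$. After $\ell$ steps we may take $\hat\epsilon_q=1/(\ii k\psi(k))$, where $k=2q/M$.

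For a density of the form $\det[\phi_q(\theta_j)]\Pf[\epsilon(\theta_j,\theta_k)]$, \cite[Theorem 1.1]{Ra} gives the Pfaffian kernel in terms of the inverse of the matrix $\iint\phi_q\,\epsilon\,\phi_{q'}$. Here that matrix is $2\pi\hat\epsilon_{q'}\delta_{q,-q'}$, and the entries $(1,1)$, $(1,2)$ and $(2,2)$ of the kernel are
\[
-\frac1{2\pi}\sum_{|q|<M/2}\frac{e^{\ii q\theta}}{\hat\epsilon_q},\qquad\frac1{2\pi}\sum_{|q|<M/2}e^{\ii q\theta},\qquad-\frac1{2\pi}\sum_{|q|>M/2}\hat\epsilon_qe^{\ii q\theta}.
\]
Putting $\theta=2\pi r/M$ and multiplying by $2\pi/M$ proves the lemma.
\end{proof}

We finally record how gap statistics depend on the kernel. Every $\psi\in\mathfrak P$ is non-decreasing on $[0,\infty)$, with $\psi(1)=1$. So all our kernels are bounded by an absolute constant. Moreover, by partial integration or summation,
\begin{equation}\label{tail}
\text{the part $k>k_0$ of $J(r)$ is }O\big(\min\{1,1/(k_0|r|)\}\big),
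\end{equation}
and the same holds for the midpoint sums if $|r|\le M/2$. Hadamard's inequality gives $\rho_l\le C^ll^{l/2}$. Hence these correlation functions determine the process, and their convergence implies weak convergence. Letting $M\to\infty$ in Lemma \ref{lem:exact}, and then taking locally uniform limits in $\psi$, proves that every $\mathcal P_\psi$ exists.

By inclusion and exclusion, the gap expectation is
\[
\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{0<x_1<\dots<x_n}F(x)\int_{[0,x_n]^l}\rho_{1+n+l}(0,x,y)\,\dd y\,\dd x .
\]
Apply Hadamard's inequality to the derivative of this series along the segment between two kernels. This shows that, for $r_F$ determined by the support of $F$,
\begin{equation}\label{cont}
\text{the gap expectations for $\mathbf K$ and $\mathbf K'$ differ by at most }C_F\|\mathbf K-\mathbf K'\|_{L^1[-r_F,r_F]} .
\end{equation}
If $D=0$, the Pfaffian equals $\det[\mathsf s(x_a-x_b)]$ whatever $J$ is. By \eqref{sumnu}, the kernel of $\psi_H$ has $|D|\le\int_0^1ke^{-\Gamma_+(1-k^2)}\dd k$. Therefore
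\begin{equation}\label{toGUE}
|\E_{\psi_H}F-\E_\infty F|\le C_F/\Gamma_+ .
\end{equation}

\section{Gap statistics and their classification}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\omega$ be the exponent fixed before \eqref{pencil}. We may assume $\delta\le\omega$.

\textsc{Case 1: $\Gamma_+>N^\omega$.} By \eqref{generic} we have $\mu\ge N^\delta$. Apply Lemma \ref{lem:gauss}(a), with a smaller regularization exponent, and then Proposition \ref{prop:relax}(i). They show that $\mathcal G_F(H)$ equals the gap expectation of the CUE up to $O(N^{-c})$. The CUE kernel is the midpoint sum for $\mathsf s$. So \eqref{cont} and \eqref{toGUE} prove the theorem in this case.

\textsc{Case 2: $\Gamma_+\le N^\omega$.} In the gauge and order of Definition \ref{def:par}, $H$ is nearly symmetric and satisfies \eqref{div}. Let $\cS_1=\{i:b_i\ge\zeta\}$, which is an initial segment. For $p\in\cS_1$ we have $b_p/(Sv)_p=\beta_p^++O(\ell/N)$. By Proposition \ref{prop:move}, Lemma \ref{lem:gauss}(b) and Proposition \ref{prop:border},
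\[
\mathcal G_F(H)=\E F\big((x_j-x_0)_{j=1}^n\big)+O(N^{-c}).
\]
Since $1+B_p^2=|m_p|^2/v_p^2$, the invariants of this pencil in Lemma \ref{lem:cong} are
\[
\nu'_p=\nu_p\quad(p\in\cS_1),\qquad\nu_p'=4\zeta(1+O(\zeta))\quad(p\in\cS_2).
\]
All of them are $\gtrsim\zeta$. By Lemma \ref{lem:cong} we may pass to $\beta_p=1/2$ and $B_p=-(1/\nu_p'-1)^{1/2}$. The random data of Lemma \ref{lem:exact} satisfy the hypotheses of Lemma \ref{lem:circ} for these parameters w.o.p. Indeed, the log-density of $\alpha_p$ has second derivative at most $-(M-1)/4$, and it is maximal where $\cot(\alpha/2)=2\varkappa_p/(M-1)$. With \eqref{tail} and \eqref{cont} we get
\[
\mathcal G_F(H)=\E_{\psi'}F+O(N^{-c}),\qquad\psi'=\prod_{p\in\cS}(1-\nu_p'+\nu_p'k^2).
\]

For $i\notin\cS_1$ we have $\nu_i\lesssim\zeta$. Definition \ref{def:par} and \eqref{ell2} give
\[
\sum_{i\notin\cS_1}\nu_i=2\gamma+O(K\zeta)=\sum_{p\in\cS_2}\nu'_p+O(K\zeta).
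\]
Hence $\psi_H(k)=\psi'(k)\exp O(K\zeta(1+k^4))$ for real $k$. Choose for $k_0$ in \eqref{tail} a small power of $N$. Then \eqref{cont} gives $\E_{\psi'}F=\E_{\psi_H}F+O(N^{-c})$.\qed

\subsection{Proof of Theorem \ref{thm:origin}}

Take $\delta_0=\omega$. In the gauge and order of Definition \ref{def:par} with $\sigma=-$, the matrix $H$ is nearly symmetric and satisfies \eqref{div}. Let $\cS_1=\{i:b_i\ge\zeta\}$. By \eqref{Rem}, $\Re m=O(K/N)$. Therefore, up to errors $O(N^{-1/2})$,
\[
B_p=0,\qquad\beta_p=\beta_p^-\ \ (p\in\cS_1),\qquad\beta_p=\zeta\ \ (p\in\cS_2),\qquad\gamma=2\sum_{j\notin\cS_1}\beta_j^- .
\]

The density of states is symmetric, so $|i(\tau)-N/2|\lesssim K$. Hence $i(\tau)$ is also the index of $H^\beta$ at an energy of size $O(K/N)$. At that energy $H^\beta$ satisfies (A)--(D), with $m=\ii+O(K/N)$. It is nearly symmetric and satisfies \eqref{div}, and its row weights are $\beta_j^-+O(K/N)$. We can thus use the same set $\cS_1$ for it. The displayed relations then hold for $H^\beta$ as well, and we can use the same $\ell_2$. Proposition \ref{prop:move}, Lemma \ref{lem:gauss}(b) and Proposition \ref{prop:border} reduce both matrices to the same pencil with the same $j_0$.\qed

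\subsection{Proof of Corollary \ref{cor:class}}

We first show that the limits are distinct. The gap laws for all $n$ determine the two-point function $1-\mathsf s^2+DJ$, and hence the product $DJ$. Let $g(k)=k\psi(k)$, and let $g_j$ and $h_j$ be the $j$-th derivatives of $g$ and $1/g$ at $k=1$. Since $|\psi|\ge1$ where $\Re k^2\ge1$, the derivatives of $1/g$ are integrable on $[1,\infty)$. Also, $g$ is odd. With $u=\ii/(\pi r)$, integration by parts gives the asymptotic expansions
\[
D(r)\simeq-\Im\Big(e^{\ii\pi r}\sum_{j\ge0}g_ju^{j+1}\Big),\qquad J(r)\simeq\Im\Big(e^{\ii\pi r}\sum_{j\ge0}h_ju^{j+1}\Big),\qquad r\to\infty .
\]
As $g_0=h_0=1$, the product $DJ$ is not identically zero, so $\mathcal P_\psi\ne\mathcal P_\infty$. The part of $DJ$ that oscillates like $e^{2\pi\ii r}$ determines the numbers
\[
\sum_{j=0}^{l+1}g_jh_{l+1-j}=\sum_{j=1}^l\Big(1-\binom{l+1}j\Big)g_jh_{l+1-j},\qquad l\ge1,
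\]
where we used the Leibniz rule for $g\cdot(1/g)=1$. For $l=1$ this is $g_1^2$, and $g_1=1+\frac{\dd\psi}{\dd k}(1)\ge1$. For $l\ge2$ it is $2lg_1g_l$ plus a polynomial in $g_1,\dots,g_{l-1}$. Thus $DJ$ determines all $g_l$, and with them the entire function $\psi$.

If $\Gamma_+\to\infty$ along a subsequence, the limit is $\mathcal P_\infty$ by Theorem \ref{thm:main} and \eqref{toGUE}. If $\Gamma_+$ is bounded, then by \eqref{sumnu} the ordered $\nu_i$ and their sum converge along a further subsequence. Then $\psi_H\to\psi\in\mathfrak P$ locally uniformly, where $\gamma$ is the limit of the sums minus the sum of the limits. By \eqref{tail} and \eqref{cont} the limit is $\mathcal P_\psi$. Since the limits are distinct, this proves (ii) and (iv), and (i) follows from \eqref{sumnu}. The function $\psi$ has no zeros exactly when $\max_i\nu_i\to0$, and in that case $\sum_i\nu_i=2\Gamma_+(1+o(1))$. This proves (iii).

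To realize a given $\psi\in\mathfrak P$, take $s_{ij}=1/N$, $\tau=0$, and Gaussian entries with independent real and imaginary parts. For $i<j$ let $\E(\Im h_{ij})^2$ be $(1-\sqrt{1-\nu_i})/(2N)$ if $i\le\log N$, and $\gamma/(2N^2)$ otherwise. Then $T$ has non-negative entries, so the given gauge is minimizing, and $\psi_H\to\psi$.\qed

\appendix
\section{Appendix}

We prove Proposition \ref{prop:relax}. Both parts couple Dyson Brownian motions through their noise, an idea from \cite{BEYY1}.

\begin{proof}[Proof of Proposition \ref{prop:relax}(i)]
We use the homogenization theorem \cite[Theorem 3.1 and Proposition 3.2]{LSY} in the following form, which is obtained by subtracting its conclusion at two indices. Let $H_0$ be deterministic and polynomially bounded. Suppose that its Stieltjes transform $m_0$ satisfies $\Im m_0(x+\ii\eta)\sim1$ for $|x-\tau|\le N^{-1/8}$ and $N^{\xi/2-1}\le\eta\le10$. Suppose that the $i$-th quantile of its free convolution with the semicircle law of variance $t$ lies within $N^{-1/4}$ of $\tau$, and let $\rho_t$ be the density of the free convolution there. Then the vector $(N\rho_t(\lambda_{i+j}-\lambda_i))_{|j|\le N^c}$ for $H_0+\sqrt t\,X_G$ is close to $(\frac N\pi(\lambda_{\lceil N/2\rceil+j}-\lambda_{\lceil N/2\rceil}))_{|j|\le N^c}$ for $X_G$.

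By \eqref{LL}, $H_0=X'$ satisfies these hypotheses w.o.p., because eigenvalues and quantiles move by $O_\prec(\sqrt t)$. The equation $m_t(z)=m_0(z+tm_t(z))$ of the free convolution and \eqref{LL} give $\rho_t=\rho(\tau)+O(N^{-c})$. The theorem also applies to $X_G$ itself, at any index within $2N^{1/3}$ of $N/2$. It therefore suffices to find one such index at which the gaps of $X_G$ are close to those of the circular ensemble. The argument works for any circular dimension $M\sim N$.

Let $X_k$ be the eigenvalues of $NX_G/\pi$, labelled from the middle, and let $Y_k$ be the circular points. Run the two equilibrium dynamics
\[
\dd X_k=\dd B_k+\Big(\sum_{l\ne k}\frac1{X_k-X_l}-\frac{\pi^2X_k}{2N}\Big)\dd s,\qquad\dd Y_k=\dd B_k+\mathrm{p.v.}\sum_{l\in\mathbb Z\setminus\{k\}}\frac{\dd s}{Y_k-Y_l}
\]
for $0\le s\le A:=N^{1/3}$, with the same Brownian motions for $|k|\le3A$. These have variance $2s$ in the orthogonal case and $s$ in the unitary case. The law of $X$ and the law of the gaps of $Y$ do not depend on $s$.

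Rigidity holds for both ensembles; see \cite{EY,La}. The mean of $Y_k-k$ over a period moves by $O_\prec(1)$. Hence $X_k-k\prec1$ and $Y_k-k\prec1$ for $|k|\le3A$. The classical two-point functions are $O(|x-y|)$ in these units \cite{Me}, so the inverse gaps have $L^{3/2}$-norm $O(N^\eps)$. For $|k|\le2A$, the difference $w_k=X_k-Y_k$ satisfies
\[
\dot w_k=\sum_{|l|\le3A,\,l\ne k}a_{kl}+O_\prec(1/A),\qquad a_{kl}=\frac1{X_k-X_l}-\frac1{Y_k-Y_l}=\frac{-(w_k-w_l)}{(X_k-X_l)(Y_k-Y_l)} .
\]
To obtain the error term, replace the particles with $|l|>3A$ by their classical locations and pair $l$ with $-l$. These locations are $l$ for $Y$, and $l+O(1+|l|^3/N^2)$ for $X$; the latter are odd in $l$ up to a shift of the index.

Let $\chi_k$ be the piecewise linear cutoff that equals $1$ for $|k|\le A$ and $0$ for $|k|\ge2A$. Then
\[
\frac{\dd}{\dd s}\sum_k\chi_kw_k^2=\sum_{k,l}\chi_k(w_k-w_l)a_{kl}+\sum_{k,l}(\chi_k-\chi_l)w_la_{kl}+O_\prec(1).
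\]
All terms of the first sum are non-positive. Since $\E|w_la_{kl}|\lesssim N^\eps|k-l|^{-2}$, the second sum has expectation $O(N^{2\eps})$. Integrating over $[0,A]$, we find a time at which
\[
\E\sum_{|k|\le A}\frac{(w_{k+1}-w_k)^2}{(X_{k+1}-X_k)(Y_{k+1}-Y_k)}\lesssim N^{2\eps},\qquad\text{so}\qquad\E\sum_{|k|\le A}|w_{k+1}-w_k|\lesssim N^{2\eps}A^{1/2}.
\]
On some block of $2N^c+1$ consecutive indices, the last sum therefore has expectation $O(N^{c+2\eps}A^{-1/2})$. The gap sequence of $Y$ is stationary in $k$, so Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relax}(ii)]
Generate the Gaussian component by an antisymmetric matrix Brownian motion. Multiply eigenvalues by $N\rho(0)$ and time by $N\rho(0)^2$. The positive eigenvalues then solve
\[
\dd X_k=\dd B_k+\Big(\sum_{l\ne k}\Big[\frac1{X_k-X_l}+\frac1{X_k+X_l}\Big]+\frac{\one(N\text{ odd})}{X_k}\Big)\dd s
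\]
up to a time $s_*\sim N^{1/4}$. If $N$ is even, $X_1$ is reflected at zero. Let $Y^\pm$ solve the same equation with the same noise, starting from the positive eigenvalues of $(1\pm N^{-1/20})NX_G'/\pi$, where $X_G'$ is an independent copy of $X_G$. At each time $Y^\pm$ has the law of its initial condition, multiplied by $1+O(t)$.

Put $A_0=N^{1/10}$, $A=N^{1/2}$ and $w=X-Y^+$. Rigidity holds for the matrix processes uniformly in time, by Lemma \ref{lem:stab}(iii) and a net argument. It shows that w.o.p.\ $w_k<0$ for all $A_0\le k\le A$ and all $s\le s_*$. So if $\max_{l\le A}w_l$ is positive, it is attained at some $k<A_0$. Put $b_l^\pm=1/((X_k\pm X_l)(Y^+_k\pm Y^+_l))$, so that $b_l^-\ge b_l^+>0$. At this index,
\[
\dot w_k\le-\sum_{l\le A,\,l\ne k}\Big[(b_l^--b_l^+)(w_k-w_l)+2b_l^+w_k\Big]+C\frac{A_0}A\le-\frac c{A_0}w_k+C\frac{A_0}A .
\]
Here $CA_0/A$ bounds the force from the indices $l>A$. The term $1/X_k$ and the reflection can only decrease a positive $w_k$.

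Since $s_*/A_0$ is a positive power of $N$, we obtain $X_k\le Y_k^++CN^{-3/10}$ for $k\le A$ at time $s_*$, w.o.p. In the same way $Y_k^-\le X_k+CN^{-3/10}$. Therefore
\[
\E|Y_k^+-X_k|\le\E(Y_k^+-Y_k^-)+CN^{-3/10}\lesssim N^{\eps-1/20}\,k .
\]
Markov's inequality proves the claim for small $c$.
\end{proof}

\end{document}
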